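\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Ob}{\mathbb{O}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bbm}{\mathbf{m}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\vol}{\mathsf{vol}}
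\DeclareMathOperator{\Vol}{\mathsf{Vol}}
\DeclareMathOperator{\EP}{\mathsf{EP}}
\DeclareMathOperator{\spe}{\mathsf{sp}}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{rmk}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{A McKay correspondence for symplectic quotients via irregular types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
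We compute the non-archimedean volume of the symplectic quotient of an arbitrary symplectic representation of an arbitrary reductive group, with or without a gerbe. The only assumptions are that stable points are dense and that the characteristic is large. Besides the twisted sectors of the orbifold formula there are new sectors, indexed by irregular types and weighted by Weil indices. The formula applies to every moduli space locally modelled on such quotients. It settles two questions left open by Groechenig, Wyss and Ziegler. It describes the volume in the absence of a gerbe, and it shows that their orbifold formula does not extend to symplectic stacks unless the new sectors are added.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this article is a McKay correspondence for symplectic quotients by reductive groups, that is, a formula for their non-archimedean volumes in terms of fixed loci.

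Let $G$ be a connected reductive group over $k=\mathbb{F}_q$, and let $(V,\omega)$ be a symplectic representation with moment map $\mu\colon V\to\gf^*$. Put
\[
\Mc=[\mu^{-1}(0)/G],\qquad X=\mu^{-1}(0)\git G,\qquad d=\dim V-2\dim G .
\]
Let $F=k((t))$ and $\Oc=k[[t]]$. The stable $F$-points of $\Mc$ carry the Liouville measure $|\omega^{d/2}|$, in which a point is weighted by the inverse order of its automorphism group. Each of them has an underlying $G$-torsor over $F$. For a torsor $P$, let $X(\Oc)^P$ be the set of stable $F$-points with torsor $P$ whose image in $X(F)$ is integral. For a function $\varphi$ on $X(k)$ we set
\[
\Vol_\varphi(P)=q^{d/2}\int_{X(\Oc)^P}\varphi(\bar x)\,|\omega^{d/2}| .
\]
If the action on the stable locus is generically free, the sets $X(\Oc)^P$ partition $X(\Oc)$ up to a null set. Summing over $P$ then gives the volume of $X(\Oc)$, which is the stringy point count of $X$ up to a power of $q$. Summing with weights $e^{2\pi i\alpha(P)}$ gives the gerbe-corrected volumes of \cite{COW,GWZ26}.

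Twisting by $P$ produces an $F$-group $\bG$ with Lie algebra $\bg$ and a representation $\bV$. A point $y$ of the extended Bruhat--Tits building of $\bG$ defines depth zero Moy--Prasad quotients $\mathsf G_y$, $\mathsf g_y$ and $\mathsf V_y$ of its stabiliser, of $\bg$ and of $\bV$. These are finite sets. The \emph{tame count} is the finite sum
\begin{equation}\label{eq:tame}
\tau_\varphi(\bG,\bV)=\sum_{\sigma}(-1)^{\dim\sigma}\frac{|\mathsf g_\sigma|}{|\mathsf G_\sigma|\,|\mathsf V_\sigma|^{1/2}}\sum_{v\in\mathsf V_\sigma,\ \mu(v)=0}\varphi(v)
\end{equation}
over the $\bG(F)$-orbits of cells of the building (see Subsection \ref{ss:building}). It is the contribution of the usual twisted sectors.

An element $Q\in\bg$ is an \emph{irregular type} if it is geometrically conjugate to a finite sum
\[
Y_1t^{-r_1}+\dots+Y_mt^{-r_m},\qquad r_1>\dots>r_m>0,
\]
where the $Y_i$ are non-zero elements of the Lie algebra of one maximal torus of $G_{\bar k}$. Its \emph{slope} is $r_1$. We allow $Q=0$, of slope $0$. The name comes from the theory of meromorphic connections. Let $\bL_Q\subset\bG$ be the centraliser of $Q$, with Lie algebra $\bl_Q$, and let $\bV^Q\subset\bV$ be its kernel. Define
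\[
w(Q)=\gamma(Q)\,\frac{|\det(\ad Q\mid\bg/\bl_Q)|}{|\det(Q\mid\bV/\bV^Q)|^{1/2}},
\]
where $\gamma(Q)$ is the Weil index of the quadratic form $\frac12\omega(Qv,v)$ on $\bV/\bV^Q$.

\begin{theorem}[McKay correspondence for symplectic quotients]\label{thm:main}
Assume that the stable points are dense in $X$ and that the characteristic of $k$ is large for $(G,V)$ in the sense of Definition \ref{def:large}. Then for every torsor $P$ and every function $\varphi$,
\[
\Vol_\varphi(P)=\sum_{Q}w(Q)\,\tau_\varphi(\bL_Q,\bV^Q).
\]
The sum runs over the $\bG(F)$-conjugacy classes of irregular types in $\bg$. There are finitely many of bounded slope, and the series converges when ordered by slope.
\end{theorem}

For a pair $(G,V)$ coming from characteristic zero, the hypothesis excludes finitely many primes. We do not assume that $V$ has an invariant Lagrangian, that $X$ has a symplectic resolution, or that $\mu^{-1}(0)$ has rational singularities.

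The formula is local on $X$, and so it applies to moduli problems. Let $\Mc=[U/\GL_n]$ now be a complex quotient stack of finite type with good moduli space $X$. We call it \emph{locally a symplectic quotient} if its completion at every closed point is isomorphic to the completion at $0$ of a linear symplectic quotient $[\mu^{-1}(0)/H]$. Examples are rigidified moduli of objects in 2-Calabi--Yau categories \cite{Da}, character stacks of closed surfaces for any reductive group \cite{GM}, and Hamiltonian reductions of smooth affine symplectic varieties \cite{Lo}.

\begin{theorem}[Volumes of symplectic moduli spaces]\label{thm:global}
Let $\Mc$ be locally a symplectic quotient. Assume that its stable locus is dense in $X$, has dimension $d$, and carries a symplectic form $\omega$. Then there is a spreading-out over a finitely generated ring $R\subset\Cb$ with the following property. For every homomorphism from $R$ to a finite field $k$ and every $x\in X(k)$, there is a $k$-form $(H,W)$ of the linear model at $x$ such that
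\[
q^{d/2}\int_{X(\Oc)_x}|\omega^{d/2}|=\sum_{P\in H^1(F,H)}\frac1{[H^P(F):(H^P)^\circ(F)]}\sum_Qw(Q)\,\tau_{\delta_0}(\bL_Q,\bW^Q).
\]
The integral is over the stable $F$-points of $\Mc$ specialising to $x$. The inner sum is formed for the group $(H^P)^\circ$, and $\delta_0$ is the indicator function of the origin.
\end{theorem}

The term $Q=0$ of Theorem \ref{thm:main} is what the orbifold formula for smooth stacks would predict. Our last result compares it with the volume.

\begin{theorem}[The role of the gerbe]\label{thm:gerbe}\leavevmode
\begin{enumerate}
\item[(a)] In Theorem \ref{thm:main}, let $G=(\prod_i\GL_{d_i})/\Gm$ act on the representations of a doubled quiver, and let $\alpha(P)$ be the Hasse invariant of the obstruction to lifting $P$ to $\prod_i\GL_{d_i}$. Then all terms with $Q\neq0$ cancel in $\sum_Pe^{2\pi i\alpha(P)}\Vol_\varphi(P)$.
\item[(b)] The terms with $Q\ne0$ do not cancel in general. For the twisted affine $A_1$ quiver variety, $\sum_P\Vol_1(P)=q+1$, whereas the terms with $Q=0$ add up to $q+1-\frac2{q+1}$.
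\end{enumerate}
\end{theorem}

\subsubsection*{Overview of previous results}

For quotients by finite groups, the McKay correspondence in this form is due to Batyrev \cite{Ba}, Denef--Loeser \cite{DL} and Yasuda \cite{Ya}. For stringy invariants with gerbes, see \cite{GS}. Groechenig, Wyss and Ziegler extended the orbifold formula to \emph{smooth} Artin stacks in \cite[Theorem 1.1]{GWZ24}, and Satriano--Usatine developed a motivic theory for such stacks \cite{SU}. The formula of \cite{GWZ24} expresses the volume as minus the value at infinity of a generating series of twisted points. Twisted points are indexed by rational points of buildings, and the Ehrhart series of an open cell $\sigma$ has the value $-(-1)^{\dim\sigma}$ at infinity. Thus \eqref{eq:tame} is their expression, with dimensions replaced by virtual dimensions.

Symplectic stacks are usually singular. For moduli of objects in 2-Calabi--Yau categories, \cite[Theorem 4.2]{GWZ26} identifies the gerbe-corrected volume with a Frobenius trace on the BPS sheaf. Combined with \cite{COW}, this gives $\chi$-independence for K3 surfaces, which was also proved in \cite{DHKSV}. The argument of \cite{GWZ26} passes through $\chi$-independence for Higgs bundles, so it is tied to general linear groups and to one integrand. The introduction of that paper leaves the meaning of the plain volume open. Its Remark 4.6 asks for the orbifold formula with general integrands. Theorem \ref{thm:global} answers the first question. Theorem \ref{thm:gerbe}(b) shows that the formula asked for in the second is false, and Theorem \ref{thm:main} corrects it. Theorem \ref{thm:gerbe}(a) gives a local explanation of the quiver case established there.

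Individual symplectic quotients have been treated through explicit desingularisations, for instance rank two Higgs moduli in \cite{KY}. The volume of $\mu^{-1}(0)(\Oc)$ itself was computed for hypertoric moment maps by Wyss \cite{Wy}. Its finiteness is governed by rational singularities, see \cite{AA,Bu,Ve}.

\subsubsection*{Methods}

We write the delta function of $\mu$ as a Fourier integral over $\bg$. This step is familiar from Witten's non-abelian localisation \cite{Wi}, and was used over finite and local fields by Hausel \cite{Ha} and Wyss \cite{Wy}. It replaces $\Mc$ by the smooth stack $[(V\oplus\gf)/G]$ with the phase $\langle\mu(v),\xi\rangle$. We integrate over the region of the \emph{quotient} where $v$ has size at most $q^{-s}$ and $\xi$ has size at most $q^{r}$. This gives a two-parameter family of integrals $I(s,r)$.

Each $I(s,r)$ can be read in two ways. As an integral over the quotient, it can be cut into pieces with Luna's slice theorem. As an alternating sum of integrals over lattices, it can be treated by Fubini's theorem and stationary phase. The passage between the two is the convexity argument of \cite{GWZ24}, which we phrase with Kottwitz's Euler--Poincar\'e functions \cite{Ko}.

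The main point is that $I(s,r)$ jumps only at closed orbits of the critical locus of the phase, and that in such an orbit $v$ and $\xi$ have closed orbits separately. Nilpotent leading terms, which make jets of $\mu^{-1}(0)$ hard to count, therefore never appear. Increasing $r$ from $I(0,0)=\tau$ picks up one semisimple leading term at a time, much as in the theory of good cosets \cite{KM}, and these terms build the irregular types. Increasing $s$ gives a recursion showing that $I(0,r)$ tends to the volume. This second step is needed because the separate lattice integrals need not converge unless $\mu^{-1}(0)$ has rational singularities.

\begin{rmk}
We work over $k((t))$ throughout. For a fixed variety in characteristic zero and almost all primes, the plain volume is computed on a log resolution by a formula involving only the residue field. It therefore has the same value over $p$-adic fields. We do not prove new cases of $\chi$-independence, and we do not express the tame counts of general groups through BPS sheaves.
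\end{rmk}

Section \ref{s:git} contains the invariant theory that we need. Section \ref{s:osc} introduces the integrals $I(s,r)$ and locates their jumps. Theorem \ref{thm:main} is proved in Section \ref{s:proof}, and the other two theorems in Section \ref{s:cons}.

\section{Invariant theory over a local field}\label{s:git}

\subsection{Symplectic data and their twists}

Let $p$ be the characteristic of $k$. We embed $F^{\mathrm{sep}}$ in the algebraically closed field $\Kb=\bar k((t^\Rb))$ of Hahn series, with valuation $\nu$ and valuation ring $\Ob$. We put $|a|=q^{-\nu(a)}$. We fix a character $\psi$ of $F$ which is trivial on $t\Oc$ and non-trivial on $\Oc$. Annihilators, dual measures and Weil indices refer to $\psi$.

From now on reductive groups are smooth but may be disconnected. Unless stated otherwise, invariants and orbits refer to the identity component. A vector is \emph{stable} if its orbit is closed and its stabiliser is finite. It is \emph{unstable} if its orbit closure contains $0$. The moment map is given by $\langle\mu(v),\xi\rangle=\frac12\omega(\xi v,v)$.

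\begin{definition}\label{def:large}
Let $V$ be a symplectic representation of a reductive $k$-group $G$. We call $p$ \emph{large} for $(G,V)$ if there is a representation $M$ of $G$ which has a stable point, contains $V$ and $\gf$, and satisfies the following.
\begin{enumerate}
\item[(a)] We have $p>\max(2,\dim M)$.
\item[(b)] The scheme-theoretic stabiliser in $G_{\bar k}$ of any collection of vectors and lines in $M_{\bar k}$ is smooth, and its number of components is prime to $p$.
\item[(c)] Let $T\subset G_{\bar k}$ be a maximal torus. Let $\Phi$ be any set of pairs $(\chi,\epsilon)$, with $\chi$ or $-\chi$ a weight of $M$ and $\epsilon\in\{0,1\}$. Then $(X^*(T)\oplus\Zb)/\Zb\Phi$ has no $p$-torsion.
\end{enumerate}
A \emph{symplectic datum} $(G,V,P)$ is such a pair together with a $G$-torsor $P$ over $F$.
\end{definition}

Suppose that $(G,V)$ is defined over a finitely generated ring $R\subset\Cb$ and that $V$ has a stable point. Then $M=V\oplus\gf$ satisfies these conditions over a dense open subset of $\Spec R$. For (b), the stabilisers are cut out by affine-linear conditions on $\mathrm{End}(M)$. They therefore belong to one family of finite type, and the claim follows from characteristic zero by constructibility.

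We will use three consequences of the definition. First, $M$ is semisimple under every reductive stabiliser as in (b), by Jantzen's theorem on representations of dimension at most $p$ \cite{Ja}. Second, $p>\dim\gf$ is not a torsion prime, so semisimple elements of $\gf$ have connected centralisers in $G^\circ$ \cite{St}. Third, $P$ becomes trivial over a tame Galois extension $F'=k'((t^{1/n}))$. Indeed $\pi_0(G)$ has order prime to $p$, and $G^\circ$-torsors split over unramified extensions by Steinberg's theorem \cite[III.2]{Se}.

We fix such a trivialisation and take $k'$ large enough that $G^\circ$ is split and all components of $G$ have $k'$-points. We write $\bG=(G^P)^\circ$. For a representation $E$ of $G$, the twist $\bE=E^P(F)$ is an $F$-subspace of $E\otimes\Kb$. Every representation used below has its weights among those of $M\oplus M^*$.

\begin{definition}
Let $U=\bigoplus_iU_i$ be a direct sum of representations and $s=(s_i)$ a tuple of real numbers. Write $t^{-s}u=(t^{-s_i}u_i)$. A vector $u\in U\otimes\Kb$ is \emph{$s$-bounded} if $f(t^{-s}u)\in\Ob$ for all $f\in\bar k[U]^{G^\circ}$. Reducing these values gives a point $\spe_s(u)\in(U\git G^\circ)(\bar k)$, which we identify with a closed orbit. We denote by $\bU(s)$ the set of $s$-bounded vectors of $\bU$. If there is a single summand, $\dep(u)\in\Rb\cup\{\infty\}$ is the supremum of the $s$ for which $u$ is $s$-bounded.
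\end{definition}

For a single summand, $\spe_s(u)=0$ if and only if $\dep(u)>s$. The invariant ring has finitely many multihomogeneous generators, and these take values in $F'$ on $\bU$. Hence the depths of vectors of $\bU$ form a discrete set, and $\spe_s$ takes finitely many values on $\bU(s)$.

\subsection{Buildings and Euler characteristics}\label{ss:building}

We refer to \cite{KP} for buildings. Let $\Bc'$ be the extended building of $G^\circ$ over $F'$, with its standard point $o$, and let $T\subset G^\circ_{k'}$ be a split maximal torus. Every $y\in\Bc'$ has the form $g(o+\lambda)$ with $g\in G^\circ(F')$ and $\lambda\in X_*(T)_\Rb$. Put $g_y=gt^{-\lambda}\in G^\circ(\Kb)$. On every representation this defines a valuation
\[
\nu_y(e)=\nu(g_y^{-1}e)=\min_\chi\big(\nu((g^{-1}e)_\chi)+\langle\chi,\lambda\rangle\big),
\]
which is independent of the choices and concave in $y$.

By tame descent \cite{Pr}, the extended building $\Bc$ of $\bG$ is the fixed locus of the twisted Galois action on $\Bc'$, and for $y\in\Bc$ the valuation $\nu_y$ descends to $\bE$. We write $\bE_{y,\ge s}$ and $\bE_{y,>s}$ for the resulting lattices. The annihilator of $\bE_{y,\ge s}$ is $\bE^*_{y,>-s}$. For a direct sum we put $\bU_{y,\ge s}=\bigoplus_i(\bU_i)_{y,\ge s_i}$. A vector $u\in\bU_{y,\ge s}$ has a \emph{leading term} $\bar u\in U(\bar k)$, the reduction of $t^{-s}g_y^{-1}u$. The closed orbit in the orbit closure of $\bar u$ is $\spe_s(u)$.

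\begin{lemma}\label{lem:convex}
Let $u\in\bU$ be stable. The set $C(s)=\{y\in\Bc\mid u\in\bU_{y,\ge s}\}$ is compact and convex. It is non-empty if and only if $u$ is $s$-bounded.
\end{lemma}

\begin{proof}
The function $h(y)=\min_i(\nu_y(u_i)-s_i)$ on $\Bc'$ is concave and Galois invariant. Its superlevel sets are compact, because the orbit map of a stable vector is finite. This gives the first claim. If $C(s)\neq\emptyset$, then $u$ is clearly $s$-bounded.

Conversely, let $u$ be $s$-bounded. The set $C(s)$ is the filtered intersection of the compact sets $C(s')$ with $s_i'\le s_i$ and $s_i'\in\Zb_{(p)}$. We may therefore assume $s_i\in\Zb_{(p)}$. By the Bruhat--Tits fixed point theorem, the maximum $h_0$ of $h$ is attained on $\Bc$. In particular it does not change when $F'$ is replaced by a larger tame extension. We must show that $h_0\geq0$.

On an apartment of $\Bc'$ containing a maximum, maximising $h$ is a linear programme with a compact set of solutions. A vertex $y=g(o+\lambda)$ of this set is determined, together with $h_0$, by equations $\langle\chi,\lambda\rangle-h_0=c_\chi$ with $c_\chi\in\Zb_{(p)}$. By Definition \ref{def:large}(c), the denominators of $\lambda$ and $h_0$ are prime to $p$. After enlarging $F'$, the element $g_y$ and the powers $t^{s_i+h_0}$ are thus defined over $F'$.

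The vector $(t^{-s_i-h_0}g_y^{-1}u_i)_i$ is integral. If $h_0<0$, all invariants of positive degree vanish on its reduction. After enlarging $k'$, the Hilbert--Mumford criterion gives a cocharacter for which this reduction has only positive weights. Moving $y$ slightly along that cocharacter increases $h$, a contradiction.
\end{proof}

Given finitely many families of lattices as above, choose a $\bG(F)$-invariant subdivision of $\Bc$ into bounded open polyhedral cells on which they are constant. We may assume that the stabiliser $\bG(F)_\sigma$ of a cell $\sigma$ fixes it pointwise. There are finitely many orbits of cells. For an invariant function $\Theta$ on $\Bc$ which is constant on cells, put
\[
\EP_\bG[\Theta]=\sum_{\sigma\bmod\bG(F)}(-1)^{\dim\sigma}\frac{\Theta(\sigma)}{\vol(\bG(F)_\sigma)} .
\]
This is unchanged by further subdivision. The quotients in \eqref{eq:tame} are $\mathsf G_y=\bG(F)_y/\bG(F)_{y,0+}$, $\mathsf g_y=\bg_{y,\ge0}/\bg_{y,>0}$ and $\mathsf V_y=\bV_{y,\ge0}/\bV_{y,>0}$.

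\begin{proposition}\label{prop:EP}
Assume that $U$ has a stable point and that $G^\circ$ acts on it with determinant $1$. Then $\bU(s)/\bG(F)$ has finite volume, and for every bounded measurable invariant function $f$ on $\bU(s)$,
\[
\int_{\bU(s)/\bG(F)}f\,\frac{du}{dg}=\EP_\bG\Big[\int_{\bU_{y,\ge s}}f\,du\Big].
\]
\end{proposition}

\begin{proof}
Almost every $u$ is stable. Let $e(u)=\EP_\bG[1_{\bU_{y,\ge s}}(u)]$. For stable $u$, the integral $\int_{\bG(F)}e(gu)\,dg$ is the sum of $(-1)^{\dim\sigma}$ over all cells $\sigma\subset C(s)$. By Lemma \ref{lem:convex} this is $1$ if $u\in\bU(s)$ and $0$ otherwise. Integrating $fe$ over $\bU$ gives the formula. The same computation without signs bounds the volume.
\end{proof}

\subsection{Slices}

We use Luna's fundamental lemma in positive characteristic \cite[Theorem 6.2]{BR}. Let $\rho\colon A\to A'$ be an equivariant morphism of smooth affine $\bar k$-varieties with an action of a reductive group. Assume that $\rho$ is \'etale at $a$ and injective on its orbit, and that the orbits of $a$ and $\rho(a)$ are closed. The lemma says that the map of quotients is \'etale at the image of $a$, and that near this point $A$ is the pullback of $A'$. Since $\Ob$ is henselian and invariants commute with flat base change, we obtain the following.
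\begin{enumerate}
\item[(L1)] The map $\rho$ is a bijection between the $\Kb$-points of $A$ and of $A'$ whose invariants are integral and reduce to those of $a$ and $\rho(a)$ respectively.
\item[(L2)] Let $x$ be such a point and $e'$ a $\Kb$-point of a further representation. Then $(x,e')$ has integral invariants if and only if $(\rho(x),e')$ does.
\item[(L3)] The Jacobian of $\rho$ with respect to invariant volume forms is a unit at these points, being an invariant function that does not vanish at $a$.
\end{enumerate}

Let $E$ be $V$ or $\gf$. We call $z\in E\otimes\Kb$ \emph{pure of depth $s$} if it is $G^\circ(\Kb)$-conjugate to $t^sz_0$, where $z_0\in E(\bar k)$ is non-zero and has a closed orbit. For $E=\gf$ this means that $z_0$ is semisimple.

\begin{construction}\label{con:slice}
Let $z\in\bE$ be pure. The $G$-orbit of the line $\bar kz_0$ in $\mathbb P(E)$ is then defined over $k$. Its quotient by $G$ is a gerbe over a finite field, hence of the form $B\widetilde H$ for a $k$-form $\widetilde H$ of the stabiliser of the line. The group $\widetilde H$ is reductive and has the same identity component as the stabiliser $H$ of $z_0$ in $G^\circ$. Representations of $G$ give representations of $\widetilde H$ over $k$, and $z$ defines a reduction $P_z$ of $P$ to $\widetilde H$.

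For each such orbit of lines we fix an $\widetilde H$-stable complement $S$ of $\gf z_0$ in $E$, defined over $k$. For $E=\gf$ we take $S=\hf=\Lie H$. For $E=V$ and $\mu(z_0)=0$, the subspace $\gf z_0$ is isotropic. In that case we follow \cite{CB}: we choose an isotropic $\widetilde H$-stable complement $D$ of $(\gf z_0)^\perp$ and put
\[
W=(\gf z_0\oplus D)^\perp,\qquad S=D\oplus W .
\]
Twisting by $P_z$ gives a subspace $\bS_z\subset\bE$. We write $\bH_z$ for the stabiliser of $z$ in $\bG$, and $\bS_z^{>s}$ for the vectors of $\bS_z$ of depth greater than $s$ with respect to $H^\circ$.

For any symplectic $\widetilde H$-subrepresentation $W'\subset V$, the triple $(\widetilde H,W',P_z)$ is again a symplectic datum, with the same $M$. Conditions (a) and (b) are immediate, and $G$-stable points are $\widetilde H$-stable. A maximal torus of $H$ is the identity component of the stabiliser of $z_0$ in a maximal torus of $G$. It is therefore cut out by weights of $M$, which gives (c).
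\end{construction}

\begin{lemma}\label{lem:slice}
There are finitely many $\bG(F)$-orbits of pure vectors $z\in\bE$ of depth $s$. Taking one $z$ from each orbit, the action map
\[
\bigsqcup_z\ \bG(F)\times_{\bH_z(F)}(z+\bS_z^{>s})\longrightarrow\{e\in\bE\mid\dep(e)=s\}
\]
is an analytic isomorphism. Let $x\in\bS_z^{>s}$, and let $e'$ lie in the twist of a further sum of representations. Then $(z+x,e')$ is $(s,s')$-bounded for $G^\circ$ if and only if $(x,e')$ is $(s,s')$-bounded for $H^\circ$.
\end{lemma}

\begin{proof}
Let $e\in\bE$ have depth $s$, and let $z_0$ represent $\spe_s(e)$. The $G$-orbit of its line is Galois stable, so $S$ is available as above. Apply (L1) to the map $G^\circ\times_HS\to E$ given by $[g,x]\mapsto g(z_0+x)$, and rescale by $t^s$. This gives a unique decomposition $e=z+x$ over $\Kb$, with $z$ pure of depth $s$ and $x$ of depth greater than $s$ in the slice at $z$.

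We claim that $s\in\Zb_{(p)}$. Since the stabiliser of the line $\bar kz_0$ is smooth, $z_0\notin\gf z_0$. So $z_0$ has a non-zero $H$-fixed component in $S$. As $S^H$ is a direct factor of $S\git H$, the Euler vector field at $z_0$ has non-zero image in $E\git G^\circ$. Hence some homogeneous invariant $f$ satisfies $\deg(f)f(z_0)\neq0$. Then $s=\nu(f(e))/\deg f$ lies in $\Zb_{(p)}$.

It follows that $t^s\in F^{\mathrm{sep}}$. The slice map is \'etale, so $z$ and $x$ are defined over $F^{\mathrm{sep}}$. The twisted Galois action preserves purity, depth and the family of slices. By uniqueness, $z$ and $x$ are defined over $F$. Thus the action map is an \'etale bijection.

The map $\spe_s$ takes finitely many values, so there are finitely many geometric orbits of $z$. Each contains finitely many $\bG(F)$-orbits, since $H^1(F,\bH_z)$ is finite for a reductive group whose component group has order prime to $p$. The last assertion is (L2).
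\end{proof}

\section{Oscillatory integrals on the quotient}\label{s:osc}

\subsection{Definitions}

Fix a symplectic datum. Let $dv$ be the self-dual measure on $\bV$, and let $d\xi$ and $dg$ be Haar measures on $\bg$ and $\bG(F)$ given by the same volume form. For a function $\varphi$ on $(V\git G^\circ)(\bar k)$ and real numbers $s,r$, put
\begin{equation}\label{eq:I}
I_\varphi(s,r)=\EP_\bG\Big[\int_{\bV_{y,\ge s}}\int_{\bg_{y,\ge-r}}\varphi(\spe_s v)\,\psi\big(\langle\mu(v),\xi\rangle\big)\,d\xi\,dv\Big].
\end{equation}
We add a superscript when the datum needs to be named.

For $s=r=0$, the integral over $\xi$ equals $\vol(\bg_{y,\geq 0})$ if $\mu(\bar v)=0$, and vanishes otherwise. We have $\vol(\bV_{y,>0})=|\mathsf V_y|^{-1/2}$ by self-duality, and $\vol(\bg_{y,>0})=\vol(\bG(F)_{y,0+})$. Therefore
\begin{equation}\label{eq:I00}
I_\varphi(0,0)=\tau_\varphi(\bG,\bV).
\end{equation}

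The map $\mu$ is a submersion at stable points. Let $d\mu$ be the measure on $\bg^*$ dual to $d\xi$, and let $\mathbf Z(s)$ be the set of stable zeros of $\mu$ in $\bV(s)$. Put
\[
\Vol_\varphi(s)=\int_{\mathbf Z(s)/\bG(F)}\varphi(\spe_sv)\,\frac{dv}{d\mu\,dg}.
\]
At a stable zero $v$, the measure $dv/(d\mu\,dg)$ is the self-dual measure on $(\bg v)^\perp/\bg v$. This is $q^{d/2}|\omega^{d/2}|$. For connected $G$, the number $\Vol_\varphi(0)$ is thus the number $\Vol_\varphi(P)$ of the introduction.

The representation $V\oplus\gf$ may have no stable point. To apply Proposition \ref{prop:EP} we enlarge it to
\[
U=V\oplus\gf\oplus M\oplus M^*,\qquad f(v,\xi,m,m^*)=\langle\mu(v),\xi\rangle+\langle m,m^*\rangle .
\]
For $a\ge0$ and dual measures, the integral of $\psi(\langle m,m^*\rangle)$ over $\bM_{y,\ge-a}\times\bM^*_{y,\ge-a}$ is $1$ for every $y$. Hence
\begin{equation}\label{eq:quot}
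I_\varphi(s,r)=\int_{\bU(s,-r,-a,-a)/\bG(F)}\varphi(\spe_sv)\,\psi(f)\,\frac{du}{dg}\qquad\text{for all }a\geq0 .
\end{equation}
The same holds when a bounded invariant function of $(v,\xi)$ is inserted in both \eqref{eq:I} and \eqref{eq:quot}.

\subsection{Stationary phase}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $(v,\xi)\in(V\oplus\gf)(\bar k)$ have a closed orbit and satisfy $\xi v=0$. If $v$ is unstable then $v=0$. If $\xi$ is unstable then $\xi=0$.
\end{lemma}

\begin{proof}
The stabiliser $G^\circ_v$ is smooth, and $\xi$ lies in its Lie algebra. Suppose that the orbit of $v$ is not closed. By Kempf's theorem \cite[Corollary 3.5]{Ke}, there is a cocharacter $\lambda$ such that $\lim_{c\to0}\lambda(c)v$ exists and lies outside the orbit of $v$, and such that $G^\circ_v$ is contained in the parabolic subgroup of $\lambda$. Then $\lim_{c\to0}\lambda(c)\xi$ exists as well. This contradicts the closedness of the orbit of $(v,\xi)$. So $v$ has a closed orbit, which proves the first claim.

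In particular $G^\circ_v$ is reductive. An unstable $\xi$ is nilpotent, so some cocharacter of $G^\circ_v$ contracts it to $0$. Then $(v,0)$ lies in the orbit of $(v,\xi)$, and $\xi=0$.
\end{proof}

\begin{proposition}\label{prop:jump}\leavevmode
\begin{enumerate}
\item[(a)] The function $r\mapsto I_\varphi(s,r)$ is a right-continuous step function, and $s\mapsto I_1(s,r)$ is a left-continuous step function. Both have finitely many jumps in each bounded interval.
\item[(b)] Let $r>2s$ and let $\varepsilon>0$ be small. Then $I_\varphi(s,r-\varepsilon)$ is the part of $I_\varphi(s,r)$ where $\dep(\xi)>-r$. Likewise $I_1(s+\varepsilon,r)$ is the part of $I_1(s,r)$ where $\dep(v)>s$, that is, $I_{\delta_0}(s,r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The domain in \eqref{eq:quot} is defined by finitely many weak inequalities, one for each multihomogeneous generator of the invariant ring. Each compares a valuation in $\frac1n\Zb\cup\{\infty\}$ with a linear function of $(s,r,a)$. This gives (a).

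For (b), put $\delta=r-2s>0$, $a=\delta/2$ and $c=(s,-r,-a,-a)$. Then $f(t^cu)=t^{-\delta}f(u)$. Let $u\in\bU(c)$, and let $u_0=(v_0,\xi_0,m_0,m_0^*)$ represent the closed orbit $\spe_c(u)$.

The vector $u$ remains in the domain when $r$ is decreased slightly if and only if all multihomogeneous invariants of positive degree in $\xi$ vanish at $u_0$. As the orbit of $u_0$ is closed, this means $\xi_0=0$. On the other hand, $\dep(\xi)>-r$ means that $\xi_0$ is unstable. So the two integrals in the first claim differ by the integral over the set $\Omega$ where $\xi_0$ is unstable and non-zero. For the second claim, take instead the set $\Omega$ where $v_0$ is unstable and non-zero.

At a critical point of $f$ we have $m=0$, $m^*=0$ and $\xi v=0$. By Lemma \ref{lem:key}, $u_0$ is not critical for $u\in\Omega$. The critical locus is closed and invariant. So for every $y$ and every $u\in\Omega\cap\bU_{y,\ge c}$, the leading term $\bar u$ is not critical either.

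Let $\Lambda=\bU_{y,\ge c+\delta}$, where $\delta$ is added to each entry. Translation by $\Lambda$ preserves leading terms, hence preserves $\Omega\cap\bU_{y,\geq c}$ and $\varphi(\spe_sv)$. For $u'\in\Lambda$, Taylor expansion gives
\[
\nu\big(f(u+u')-f(u)-df_u(u')\big)\ge\delta>0 .
\]
Since $\bar u$ is not critical, some component of $df_u$ satisfies $\nu_y((df_u)_i)=-c_i-\delta$. Thus $df_u$ does not lie in the annihilator of $\Lambda$, and $\psi(f)$ has integral zero over $u+\Lambda$. The integral over $\Omega\cap\bU_{y,\ge c}$ therefore vanishes for every $y$. Proposition \ref{prop:EP} completes the proof.
\end{proof}

\section{The proof of the McKay correspondence}\label{s:proof}

\subsection{Localisation at irregular types}

We recall Weil's formula \cite{We}. Let $\bV'$ be a symplectic $F$-vector space, and let $Y\in\mathfrak{sp}(\bV')$ be invertible. If a lattice $\Lambda$ contains its annihilator for the symmetric form $\omega(Y\cdot,\cdot)$, then
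\begin{equation}\label{eq:weil}
\int_\Lambda\psi\big(\tfrac12\omega(Yv,v)\big)\,dv=\gamma(Y)\,|\det Y|^{-1/2}.
\end{equation}
Suppose that $\eta\in\mathfrak{sp}(\bV')$ and that $Y^{-1}\eta$ is topologically nilpotent. The operator $Y^{-1}\eta$ is self-adjoint for this form, and $p$ is odd. The binomial series for $(1+Y^{-1}\eta)^{1/2}$ is therefore an isometry between the forms of $Y+\eta$ and $Y$. Hence
\begin{equation}\label{eq:stable}
\gamma(Y+\eta)=\gamma(Y),\qquad|\det(Y+\eta)|=|\det Y| .
\end{equation}

Irregular types and their weights are defined for any symplectic datum as in the introduction. Those with a single term of slope $r$ are the pure elements of $\bg$ of depth $-r$. By Lemma \ref{lem:slice}, an irregular type of slope $r>0$ can be written uniquely as $Q=Y+Q'$, where $Y\in\bg$ is pure of depth $-r$ and $Q'\in\bl_Y$ is an irregular type of smaller slope. Every such sum is an irregular type. So conjugacy classes of $Q$ correspond to pairs consisting of a $\bG(F)$-class of $Y$ and an $\bL_Y(F)$-class of $Q'$.

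The centraliser and kernel of $Q$ are those of $Q'$ in $\bL_Y$ and $\bV^Y$. By Construction \ref{con:slice} and induction, $(\bL_Q,\bV^Q)$ comes from a symplectic datum, so its tame count is defined. The function $\varphi$ is pulled back to its quotient. By \eqref{eq:stable}, and the same estimate for the determinant on $\bg/\bl_Y$,
\begin{equation}\label{eq:mult}
w(Y+Q')=w(Y)\,w^{\bL_Y,\bV^Y}(Q').
\end{equation}
Finally, $\gf$ acts faithfully on $M$, so every slope is minus the valuation of an eigenvalue of an endomorphism of $\bM$. All slopes thus lie in $\frac1{(\dim M)!}\Zb$. By Lemma \ref{lem:slice}, there are finitely many classes of bounded slope.

\begin{proposition}\label{prop:local}
For every symplectic datum, every $\varphi$ and every $r\ge0$,
\[
I_\varphi(0,r)=\sum_{Q\text{ of slope }\le r}w(Q)\,\tau_\varphi(\bL_Q,\bV^Q).
\]
\end{proposition}

\begin{proof}
We will show that for $r>0$ and small $\varepsilon>0$,
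\begin{equation}\label{eq:wall}
I_\varphi(0,r)-I_\varphi(0,r-\varepsilon)=\sum_Yw(Y)\,I_\varphi^{\bL_Y,\bV^Y}(0,r-\varepsilon),
\end{equation}
where $Y$ runs over the classes of pure elements of depth $-r$. Given this, the proposition follows by induction on $\lfloor(\dim M)!\,r\rfloor$ from \eqref{eq:I00}, \eqref{eq:mult} and Proposition \ref{prop:jump}(a).

By Proposition \ref{prop:jump}(b), the left side of \eqref{eq:wall} is the part of \eqref{eq:quot} where $\dep(\xi)=-r$. Decompose it by Lemma \ref{lem:slice}. Fix $Y$, write $\bL=\bL_Y$ and $\bl=\bl_Y$, and put $\xi=Y+\eta$ with $\eta\in\bl$ of depth greater than $-r$.

The element $\eta$ commutes with $Y$. Its eigenvalues on $\bg$ and $\bV$ have valuation greater than $-r$, since the coefficients of its characteristic polynomials are invariants. The non-zero eigenvalues of $Y$ have valuation exactly $-r$. The Jacobian $|\det(\ad(Y+\eta)\mid\bg/\bl)|$ of the slice map is therefore $|\det(\ad Y\mid\bg/\bl)|$. We use the last assertion of Lemma \ref{lem:slice}, apply Proposition \ref{prop:EP} to $\bL$, and integrate out $(m,m^*)$. The contribution of $Y$ becomes
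\begin{equation}\label{eq:Ypart}
|\det(\ad Y\mid\bg/\bl)|\;\EP_\bL\Big[\int_{\substack{\eta\in\bl_{y,\ge-r}\\ \dep(\eta)>-r}}\int_{\bV_{y,\ge0}}\varphi(\spe_0v)\,\psi\big(\langle\mu(v),Y+\eta\rangle\big)\,dv\,d\eta\Big].
\end{equation}

Write $v=v^Y+v'$ according to $\bV=\bV^Y\oplus\bV'$, where $\bV'=Y\bV$. This decomposition is $\omega$-orthogonal and splits all the lattices. The phase is
\[
\langle\mu(v^Y),\eta\rangle+\tfrac12b(v',v'),\qquad b=\omega\big((Y+\eta)\cdot,\cdot\big).
\]
On $\bV'$, the leading term of $Y+\eta$ at $y$ is the sum of an invertible operator and a commuting nilpotent one. So $Y+\eta$ lowers $\nu_y$ by exactly $r$. The $b$-annihilator of $\bV'_{y,>0}$ is thus $\bV'_{y,\ge r}$, which is contained in $\bV'_{y,>0}$.

Translation by $\bV'_{y,\ge r}$ preserves $\varphi(\spe_0v)$. Averaging over it shows that only $v'\in\bV'_{y,>0}$ contribute. For these $v'$ we have $\varphi(\spe_0v)=\varphi(\spe_0v^Y)$. By \eqref{eq:weil} and \eqref{eq:stable}, the integral over $v'$ is $\gamma(Y)|\det(Y\mid\bV')|^{-1/2}$, independently of $y$ and $\eta$.

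So \eqref{eq:Ypart} is $w(Y)$ times the part of $I_\varphi^{\bL,\bV^Y}(0,r)$ where $\dep(\eta)>-r$. By Proposition \ref{prop:jump}(b) for $\bL$, this part is $I_\varphi^{\bL,\bV^Y}(0,r-\varepsilon)$. This proves \eqref{eq:wall}.
\end{proof}

\subsection{Convergence to the volume}

\begin{proposition}\label{prop:conv}
Let $(G,V,P)$ be a symplectic datum such that the stable points are dense in $\mu^{-1}(0)\git G^\circ$. Then for all $s$ and $\varphi$ the integral $\Vol_\varphi(s)$ converges absolutely, and
\[
\lim_{r\to\infty}I_\varphi(s,r)=\Vol_\varphi(s).
\]
\end{proposition}

\begin{proof}
We argue by induction on $\dim G$. If $\dim G=0$, then $I_\varphi(s,r)=\Vol_\varphi(s)$ for all $r$. Let $\dim G>0$. Since $\spe_s$ takes finitely many values, it suffices to treat indicator functions of points. For these, both sides factor along the orthogonal decomposition $V=V^{G^\circ}\oplus V_1$. So we may assume $V^{G^\circ}=0$. The stable locus of the quotient has dimension $d$, is non-empty, avoids the origin and is preserved by scaling. Hence $d>0$.

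\medskip
\noindent\emph{First step: $\varphi$ is the indicator function of a non-zero closed orbit $G^\circ z_0$.} Let $r>2s$. If $\mu(z_0)\ne0$, the volume vanishes. So does $I_\varphi(s,r)$, because the integral over $\xi$ in \eqref{eq:I} forces $\mu(\bar v)=0$.

Assume that $\mu(z_0)=0$. Lemma \ref{lem:slice} splits both sides into finitely many contributions, indexed by pure vectors $z$. Fix one, and use the notation of Construction \ref{con:slice}. Choose an $\widetilde H$-stable decomposition $\gf=\hf\oplus\mf$. Let $x=x_D+x_W\in D\oplus W$. We have $\hf z_0=0$, and $D$ is isotropic, $\hf$-stable and orthogonal to $W$. Therefore
\begin{equation}\label{eq:muW}
\mu(z_0+x)|_\hf=\mu_W(x_W),
\end{equation}
where $\mu_W$ is the moment map of $H$ on $W$. Consider the $H$-equivariant map
\[
\rho\colon S\to\mf^*\oplus W,\qquad x\mapsto\big(\mu(z_0+x)|_\mf,\ x_W\big).
\]
It fixes the origin and is \'etale there, since $\omega$ pairs $D$ perfectly with $\mf z_0$. By Luna's lemma and \eqref{eq:muW}, the stable points are dense in $\mu_W^{-1}(0)\git H^\circ$ near the origin, and by scaling everywhere. Moreover $\dim H<\dim G$, because $V^{G^\circ}=0$. So the induction hypothesis applies to $(\widetilde H,W,P_z)$.

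Now use the coordinates $\zeta=\mu(z+x)|_{\bbm}$ and $x_W$ on $\bS_z^{>s}$. By (L1), they identify it with the set of pairs for which $(t^{-2s}\zeta,t^{-s}x_W)$ has positive depth. This holds first over $\Kb$, and then over $F$ because the map is \'etale and defined over $F$. By (L2) the identification respects the domain of \eqref{eq:quot}. By (L3), its Jacobian and that of the slice map have constant absolute value. In the new coordinates, $\mu=(\mu_W(x_W),\zeta)$.

It follows that for some constant $c_z>0$ the contribution of $z$ to $\Vol_\varphi(s)$ is $c_z\Vol_{\delta_0}^{\bH_z^\circ,\bW}(s)$. By Proposition \ref{prop:EP}, its contribution to $I_\varphi(s,r)$ is, with the same constant,
\[
c_z\EP_{\bH_z^\circ}\Big[\int\!\!\int_{\bg_{y,\ge-r}}\psi\big(\langle\mu_W(x_W),\xi_\hf\rangle+\langle\zeta,\xi_\mf\rangle\big)\,d\xi\,d\zeta\,dx_W\Big].
\]
Here the outer integral is over the pairs $(\zeta,x_W)\in\bbm^*_{y,\ge2s}\times\bW_{y,\ge s}$ with unstable leading term.

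The integral over $\xi_\mf$ restricts $\zeta$ to $\bbm^*_{y,>r}$. There the leading term of $\zeta$ vanishes, so the condition on the pair becomes $\dep(x_W)>s$. The integral over $(\zeta,\xi_\mf)$ then equals $1$. The contribution of $z$ is thus $c_zI_{\delta_0}^{\bH_z^\circ,\bW}(s,r)$, and it has the required limit by induction.

\medskip
\noindent\emph{Second step: the origin.} The first step proves the proposition for $\varphi=1-\delta_0$ and all $s$. It remains to treat $\varphi=1$. For $r\ge2s+2$, Proposition \ref{prop:jump} gives
\[
I_1(s,r)=J(r)+I_1(s+1,r),\qquad J(r)=\sum_{s\le s'<s+1}I_{1-\delta_0}(s',r).
\]
Only depths $s'$ of vectors of $\bV$ contribute to $J(r)$, and these form a finite set independent of $r$. By the first step, $J(r)$ tends to the finite number $J=\sum_{s\le s'<s+1}\Vol_{1-\delta_0}(s')$.

The substitution $(v,\xi)\mapsto(tv,t^{-2}\xi)$ shows that $I_1(s+1,r)=q^{-d}I_1(s,r-2)$. Thus
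\[
I_1(s,r)=J(r)+q^{-d}I_1(s,r-2).
\]
The function $r\mapsto I_1(s,r)$ is bounded on bounded intervals, and $d>0$. So it tends to $J/(1-q^{-d})$. On the other hand, stable vectors have finite depth, and multiplication by $t$ scales the volume by $q^{-d}$. Hence $\Vol_1(s)=J/(1-q^{-d})$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r\to\infty$ in Proposition \ref{prop:local} and apply Proposition \ref{prop:conv} with $s=0$. This gives
\begin{equation}\label{eq:main}
\Vol_\varphi(0)=\sum_Qw(Q)\,\tau_\varphi(\bL_Q,\bV^Q)
\end{equation}
for every symplectic datum with dense stable locus, whether or not $G$ is connected.
\end{proof}

\section{Gerbes and moduli spaces}\label{s:cons}

\subsection{Cancellation of irregular types}

\begin{lemma}\label{lem:split}
If $\bL_Q$ contains a non-trivial central $F$-split torus acting trivially on $\bV^Q$, then $\tau_\varphi(\bL_Q,\bV^Q)=0$.
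\end{lemma}

\begin{proof}
A non-zero cocharacter of this torus defines a flow by translations on the extended building of $\bL_Q$. The flow commutes with $\bL_Q(F)$ and preserves stabilisers and the lattices in $\bl_Q$ and $\bV^Q$. On the quotient of the building by $\bL_Q(F)$ it induces a circle action without fixed points. The tame count is the integral of a circle-invariant constructible function with respect to the compactly supported Euler characteristic, so it vanishes.
\end{proof}

For example, if $G$ is a split torus, only $Q=0$ contributes. Indeed, by Definition \ref{def:large}(c), the weights vanishing on a non-zero $Q$ also vanish on a non-trivial subtorus.

\begin{proof}[Proof of Theorem \ref{thm:gerbe}(a)]
Fix a torsor $P$ and an irregular type $Q\ne0$. The pairs $(P',Q')$ which are geometrically isomorphic to $(P,Q)$ are classified by $H^1(F,\bL_Q)$. Since $V$ has an invariant Lagrangian, all Weil indices are $1$. So these pairs have the same slope and the same weight. We show that their terms add up to zero.

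As $p>\sum_id_i$, the element $Q$ has a unique traceless lift to the twist of the algebra $\prod_i\mathrm{Mat}_{d_i}$. The lift generates an \'etale $F$-algebra $K\neq F$. The torus $\bA=(\mathrm{Res}_{K/F}\Gm)/\Gm$ is central in $\bL_Q$. It acts trivially on $\bV^Q$, because a representation of the quiver commuting with $Q$ commutes with $K$.

If $K$ is not a field, $\bA$ contains a non-trivial split torus, and all terms vanish by Lemma \ref{lem:split}. If $K$ is a field, then $H^1(F,\bA)=\ker(\Br F\to\Br K)$ is cyclic of order $[K:F]>1$. This group acts on $H^1(F,\bL_Q)$ by twisting. Such a twist changes neither the group nor its representation $\bV^Q$. It moves the building by a translation along $\bA$, which does not affect the lattices. So it preserves the tame count. But it shifts $\alpha$ by the invariant of the corresponding Brauer class. The sum of the terms is therefore unchanged when multiplied by a root of unity different from $1$, and is zero.
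\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gerbe}(b)]
Take the doubled affine $A_1$ quiver with dimension vector $(1,1)$, and let Frobenius exchange the two vertices. Then $G$ is the norm one torus of $\mathbb F_{q^2}/\mathbb F_q$, the space $V$ is a Hermitian plane, and $\mu$ is the Hermitian norm. There are two torsors, and for each the building is a point.

For the trivial torsor, $\mathsf V=V$ contains $q^3+q^2-q$ isotropic vectors, so the tame count is $(q^2+q-1)/(q+1)$. For the other torsor all valuations on $\bV$ lie in $\frac12+\Zb$. Then $\mathsf V=0$ and the tame count is $q/(q+1)$. These add up to $q+1-\frac2{q+1}$.

For either torsor there are $(q-1)q^{r-1}$ irregular types of each integer slope $r\ge1$. Their quadratic forms are split, so their weight is $q^{-2r}$. They contribute
\[
\sum_{r\ge1}(q-1)q^{r-1}q^{-2r}\frac q{q+1}=\frac1{q+1}.
\]
The two volumes are therefore $q$ and $1$.
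\end{proof}

The total $q+1$ is $q^{-1}$ times the number of points of the minimal resolution $T^*\mathbb P^1$, as it must be. Up to a smooth factor, this is the singularity of the moduli space of rank two Higgs bundles on a curve of genus two at a sum of two distinct conjugate rank one objects. So the failure already occurs among the spaces studied in \cite{GWZ26}.

\begin{example}
Here is a case with ramified irregular types and no symplectic resolution. Let $G=\SL_2$ and $V=k^2\otimes k^{2N}$, where $k^{2N}$ is a split quadratic space and $N\ge4$. Then $X$ is the closure of the minimal nilpotent orbit of $\mathfrak{so}_{2N}$. There is one torsor, and all Weil indices are $1$.

An alcove has two vertices and one edge. The pairs $(\mathsf G,\mathsf V)$ on them are $(\SL_2(k),V)$, $(\SL_2(k),0)$ and $(k^\times,0)$. Summing Gauss sums over the zero, nilpotent and regular semisimple elements of $\mathfrak{sl}_2(k)$ gives
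\[
|\mu^{-1}(0)(k)|=q^{-3}\big(q^{4N}+(q^2-1)q^{3N}+(q^3-q^2)q^{2N}\big),
\quad\text{so}\quad
\tau_1=\frac{q^{2N-1}+q^2-2q}{q^2-1}+q^{N-1}.
\]
An irregular type of slope $r>0$ has weight $q^{(2-2N)r}$, kernel zero and a torus as centraliser. Split tori contribute nothing by Lemma \ref{lem:split}. For each $m\geq1$ there are $(q-1)q^{m-1}$ unramified elliptic classes of slope $m$, with tame count $q/(q+1)$. There are also $2(q-1)q^{m-1}$ ramified classes of slope $m-\frac12$, with tame count $\frac12$. Theorem \ref{thm:main} gives
\[
\Vol_1=\tau_1+\frac{q-1}{q^{2N-3}-1}\Big(\frac1{q+1}+q^{N-2}\Big)
=\frac{(q^N-1)(q^{2N-2}-1)(q^{N-2}+1)}{(q^2-1)(q^{2N-3}-1)} .
\]
This can be checked independently. Blowing up the vertex resolves $X$, with exceptional divisor the isotropic Grassmannian $\mathrm{OG}(2,2N)$ of log discrepancy $2N-3$. The resulting volume is $(q-1)|\mathrm{OG}(2,2N)(k)|/(q^{2N-3}-1)$, which is the same number. The denominator $q^{2N-3}-1$ comes entirely from the irregular types.
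\end{example}

\subsection{Passage to moduli spaces}

It remains to find linear models over the residue field itself. For 2-Calabi--Yau categories this is done in \cite[Sections 2 and 3]{GWZ26}. In general we carry out the descent in characteristic zero and then spread out.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Start with any spreading-out. Let $U^{\mathrm{cl}}\subset U$ be the constructible set of points which are geometrically closed in their fibre of $\Mc\to X$. Let $u\in U^{\mathrm{cl}}$ lie over the generic point of $\Spec R$. Its residue field $\kappa$ embeds into $\Cb$ over $R$. Let $H$ be its stabiliser.

By \cite{AHR}, the completion of $\Mc_\kappa$ at $u$ is $[\Spf A/H]$ for a complete local $\kappa$-algebra $A$. Let $W$ be its tangent space and $C\subset W$ its tangent cone. By assumption, over $\Cb$ the algebra $A$ is equivariantly isomorphic to $\widehat\Oc_{C,0}$, and $C=\mu^{-1}(0)$ for some invariant symplectic form on $W$.

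Both properties descend to $\kappa$. The invariant alternating forms whose moment map vanishes on the scheme $C$ form a $\kappa$-vector space. Those which are non-degenerate and cut out $C$ form a non-empty open subset, which has a $\kappa$-point. The equivariant isomorphisms $A\simeq\widehat\Oc_{C,0}$ inducing the identity on associated graded rings form a torsor under a pro-unipotent group. Such a torsor is trivial in characteristic zero.

By equivariant Artin approximation and Luna's fundamental lemma for stacks \cite{AHR}, the pointed stacks $(\Mc_\kappa,u)$ and $([C/H],0)$ have a common \'etale neighbourhood. It is pulled back from a common \'etale neighbourhood of their moduli spaces with a $\kappa$-rational base point.

On this neighbourhood, the ratio of the two Liouville forms is invertible on the stable locus. The stabiliser strata of $C\git H$ have even dimension, so the non-stable locus has codimension at least two. The ratio and its inverse are thus regular on the normalisation of the moduli space. They satisfy monic equations over its structure sheaf.

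All of these data spread out over a dense open subset of the closure of $u$ in $U$. So do the density of the stable points and the conditions of Definition \ref{def:large}. By noetherian induction, finitely many such subsets cover $U^{\mathrm{cl}}$ after localising $R$.

Now let $x\in X(k)$. Gerbes over $k$ are neutral and $\GL_n$-torsors over $k$ are trivial, so $x$ lifts to a $k$-point of $U^{\mathrm{cl}}$. This gives a model $(H,W)$ over $k$. By Hensel's lemma, the $F$-points of $\Mc$ specialising to $x$ are identified with those of $[\mu^{-1}(0)/H]$ specialising to $0$. The monic equations show that the ratio of the Liouville forms has absolute value $1$ at these points.

The stable points of the model with torsor $P$ form the quotient of the stable zeros of $\mu$ in $\bW$ by $H^P(F)$. Their contribution is therefore $\Vol_{\delta_0}(0)/[H^P(F):(H^P)^\circ(F)]$, computed for the datum $(H,W,P)$. Summing over $P$ and applying \eqref{eq:main} proves the theorem.
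\end{proof}

\end{document}
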